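\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{deff}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\mbf}{\mathbf}
\newcommand{\pa}{\partial}
\newcommand{\ddt}{\frac{d}{dt}}

\title{Finite-time breakdown of boundary layers\\ with the no-slip and Navier boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the unsteady Prandtl boundary layer under a steady outer flow breaks down in finite time whenever the outer flow has a non-degenerate rear stagnation point. This covers the impulsively started circular cylinder, for which van Dommelen and Shen found a singularity numerically in 1980. The data need not be large, symmetric or analytic, and we exclude every weak solution whose normal velocity stays bounded. We deduce an unconditional result for the two-dimensional Navier-Stokes equations, with the no-slip condition or with a slip length $\nu^{\gamma}$, $\gamma\geq 1/2$. For the solution starting from the Euler flow itself, with no force and no perturbation, the normal velocity leaves the Prandtl scale $\sqrt{\nu}$ before a time which is independent of $\nu$. The proof uses a Fisher information built from the vorticity and the Bernoulli function.
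\end{abstract}

\noindent\textbf{Keywords:} Boundary layers $\cdot$ Prandtl expansion $\cdot$ Unsteady separation $\cdot$ Inviscid limit $\cdot$ Navier friction boundary condition.

\section{Introduction}

One of the oldest questions about fluids of small viscosity is how long the influence of a wall remains confined to a thin, attached layer \cite{prandtl,E}. Behind a bluff body the layer is observed to separate after a short time. In this paper we prove that the boundary layer description must indeed fail in finite time, both for the no-slip condition and for Navier conditions with a small slip length.

Let $\Omega\subset\R^2$ be a smooth bounded domain or the exterior of a smooth bounded obstacle. In a collar $\{r<r_0\}$ of the boundary, let $r$ be the distance to $\pa\Omega$, $x$ the arc length of the nearest boundary point, $\mbf t$ the unit tangent and $\mbf n$ the inward normal. We consider the \emph{Navier-Stokes equations} with \emph{slip length} $\ell_\nu\geq0$:
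\begin{equation}\label{ns}
\begin{cases}
\pa_t\mbf u^\nu+\mbf u^\nu\cdot\nabla\mbf u^\nu+\nabla p^\nu=\nu\Delta\mbf u^\nu,\qquad \nabla\cdot\mbf u^\nu=0;\\
\mbf u^\nu\cdot\mbf n=0,\qquad \mbf u^\nu\cdot\mbf t=\ell_\nu\,\pa_r\mbf u^\nu\cdot\mbf t&\text{on }\pa\Omega.
\end{cases}
\end{equation}
The case $\ell_\nu=0$ is the no-slip condition. Let $\mbf u^E$ be a steady Euler flow, and let $U(x)$ be its tangential velocity on a component of $\pa\Omega$. Suppose that $\ell_\nu/\sqrt\nu\to\sigma\in[0,\infty)$, as for $\ell_\nu=\nu^\gamma$ with $\gamma\geq1/2$. Prandtl's theory predicts that, with $y=r/\sqrt\nu$,
\begin{equation}\label{ansatz}
\mbf u^\nu\cdot\mbf t\sim u(t,x,y),\qquad \mbf u^\nu\cdot\mbf n\sim\sqrt\nu\,v(t,x,y)
\end{equation}
near the wall, where $(u,v)$ solves the \emph{Prandtl equations}
\begin{equation}\label{prandtl}
\begin{cases}
\pa_tu+u\pa_xu+v\pa_yu=\pa_{yy}u+UU',\qquad \pa_xu+\pa_yv=0;\\
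u=\sigma\pa_yu,\quad v=0\quad\text{at }y=0;\qquad \lim_{y\to+\infty}u=U.
\end{cases}
\end{equation}
See \cite{wwx} for the dependence on $\gamma$. The most basic prediction of the theory is the size of the normal velocity:
\begin{equation}\label{attached}
|\mbf u^\nu\cdot\mbf n|\leq M(\sqrt\nu+r),\qquad\text{with $M$ independent of }\nu.
\end{equation}

For analytic data and short times the expansion was justified by Sammartino and Caflisch \cite{sc}. In the opposite direction, the results of Grenier \cite{grenier} (no slip), Paddick \cite{paddick} ($\gamma=1/2$) and Quarisa and Rodrigo \cite{qr} (general $\gamma$) give the following.

\begin{theorem}[\cite{grenier,paddick,qr}]\label{old}
Let $\ell_\nu=\nu^\gamma$ with $\gamma\in[1/2,\infty]$. There is a shear layer in the half-plane, with a profile which is linearly unstable for the Euler equation, such that for every $N$ some perturbations of initial size $\nu^N$ reach the size $c\,\nu^{\min\{\gamma-1/2,\,1/4\}}$ in $L^\infty$ at times $T^\nu\to0$.
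\end{theorem}

The instability was improved to order one in \cite{gn}, with a small additional force, and that result was extended to $\gamma>1/2$ in \cite{qr2}. In all these works an unstable layer is placed in the initial datum, together with a perturbation tuned to the viscosity. They do not say what happens to a given flow which is left to itself.

The standard example of such a flow is the \emph{impulsively started cylinder}. Here $\mbf u^\nu(0)=\mbf u^E$ is the potential flow past the unit disc, so that $U=2\sin x$ and $u(0)=U$. Sears and Telionis \cite{st} proposed that unsteady separation corresponds to a singularity of \eqref{prandtl}. Van Dommelen and Shen \cite{vds} computed one for the cylinder, at which $v$ becomes unbounded. See \cite{cb} for a recent study of the corresponding Navier-Stokes flows.

To our knowledge, there has been no proof of breakdown for this problem. Blow-up for \eqref{prandtl} was proved by E and Engquist \cite{ee} for $U=0$, and by Kukavica, Vicol and Wang \cite{kvw} for $U$ proportional to $\sin x$; see also \cite{cgim}. These results concern odd data which are large in a suitable sense, and the blow-up is detected on the line of symmetry. That mechanism is absent after an impulsive start, because then $|u|\leq|U|$, which bounds $\pa_xu$ on the lines where $U=0$. Other related results concern the onset of back-flow \cite{wz}, the inviscid Prandtl equations \cite{cgm}, and steady separation \cite{dm,swz,dgim}.

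Our main results are Theorems \ref{mainP} and \ref{mainNS}. We assume only that the outer flow has a \emph{non-degenerate rear stagnation point}:
\begin{equation}\label{rear}
U(x_+)=0,\qquad U'(x_+)<0\qquad\text{for some }x_+.
\end{equation}
We prove that there is a time $T_*<\infty$ beyond which \eqref{prandtl} has no solution, not even a weak one, with $|v|\lesssim1+y$. The admissible data include the impulsive start and every layer of finite displacement thickness with no back-flow and no overshoot. We then prove that the solutions of \eqref{ns} starting from $\mbf u^E$ satisfy
$$
\lim_{\nu\to0}\ \sup_{0<t<T_*,\ r<r_0}\ \frac{|\mbf u^\nu\cdot\mbf n|}{\sqrt\nu+r}=+\infty .
$$
Thus \eqref{attached} is false for a fixed datum and without a force, in the whole range $\gamma\geq1/2$. No perturbation of the datum of size $o(\nu^{1/4})$ in $L^2$ can restore it.

Some assumption like \eqref{rear} is necessary, since for constant $U$ the heat equation provides global solutions. We do not identify the profile of the singularity, and we do not decide whether $\mbf u^\nu\to\mbf u^E$ in $L^2$.

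Several tools in the proof are classical: the maximum principle for the Bernoulli function \cite{nickel,os}, commutator estimates as in \cite{dpl}, Gaussian weights as in \cite{aronson}, and Kato's corrector \cite{kato}. The central estimate is modelled on the decay of the Fisher information along the heat flow \cite{mckean}.

\medskip\noindent\textbf{\underline{Organization of the paper.}} In Section \ref{sec2} we define weak solutions of \eqref{prandtl}, regularize them and prove two sign constraints. In Section \ref{sec3} we obtain estimates which do not depend on the size of $v$. In Section \ref{sec4} we state and prove the main results.

\section{Prandtl equation with a mixed boundary condition}\label{sec2}

Let $\T$ be a circle of any length, $\Pi=\T\times\R_+$, $U\in C^\infty(\T)$ and $\sigma\in[0,\infty)$. We write $f_\pm=\max\{\pm f,0\}$, $\omega=\pa_yu$ and $\psi=\int_0^yu$. When $\sigma=0$, terms containing $\sigma^{-1}$ are omitted and test functions are required to vanish at $y=0$.

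\begin{deff}\label{def}
A \emph{solution} of \eqref{prandtl} on $[0,T]$ with datum $u_0\in U+L^2(\Pi)$ is a function $u$ such that:
\begin{enumerate}
\item $u-U\in L^\infty(0,T;L^2(\Pi))$, $\omega\in L^2((0,T)\times\Pi)$, and $u|_{y=0}=0$ if $\sigma=0$;
\item $v:=-\pa_x\psi$ is a function, and $|v|\leq M(1+y)$ for some $M<\infty$;
\item for every test function $\varphi\in C_c^\infty([0,T)\times\overline\Pi)$,
\begin{equation}\label{weak}
\iiint\big(u\varphi_t+u^2\varphi_x+uv\varphi_y-\omega\varphi_y+UU'\varphi\big)-\frac1\sigma\iint u\varphi|_{y=0}+\iint u_0\varphi|_{t=0}=0.
\end{equation}
\end{enumerate}
\end{deff}

Condition 2 holds in particular when $\pa_xu$ is bounded. Mollifying $u$ and $v$ in $x$ and using $\pa_xu=-\pa_yv$, we find $\iint u^2\varphi_x=-2\iint v\,\pa_y(u\varphi)$. This removes all $x$-derivatives from \eqref{weak}. Hence, for almost every $x$,
\begin{equation}\label{column}
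\ddt\int u\varphi\,dy+\int\big(\omega\varphi'+uv\varphi'+2v\omega\varphi\big)dy+\frac1\sigma u\varphi|_{y=0}=UU'\int\varphi\,dy
\end{equation}
for all test functions $\varphi(y)$, and by density for exponentially decaying ones in $H^1$. For given $v$ this is a linear parabolic equation in $(t,y)$. In particular $u(\cdot,x,\cdot)\in C([0,T];L^2_{\rm loc})$, with initial value $u_0(x,\cdot)$.

\subsection{Regularization in the normal variable}

For $0<h<1$, let $S^\pm$ be the integral operators on $\R_+$ with kernels
$$
K^\pm(y,y')=\frac1{2h}\Big(e^{-|y-y'|/h}\pm\frac{\sigma-h}{\sigma+h}e^{-(y+y')/h}\Big).
$$
The operator $S^+$ inverts $1-h^2\pa_{yy}$ with the boundary condition of \eqref{prandtl}. Moreover
$$
K^+\geq0,\qquad S^+1=1-\frac{h}{\sigma+h}e^{-y/h},\qquad \pa_yK^\pm=-\pa_{y'}K^\mp .
$$
Set $u_h=S^+u$, $v_h=S^-v$, $\omega_h=\pa_yu_h$ and $\tau_h=\omega_h|_{y=0}$. The function $\psi_h=S^-\psi$ satisfies $\pa_y\psi_h=u_h$, $\pa_x\psi_h=-v_h$ and $\psi_h-\psi=h^2\omega_h$. Therefore $u_h$ and $\omega_h$ are Lipschitz in $x$, with constants $C_hM(1+y)$, and
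\begin{equation}\label{bch}
\pa_xu_h+\pa_yv_h=0,\qquad u_h|_{y=0}=\sigma\tau_h,\qquad v_h|_{y=0}=-h^2\pa_x\tau_h .
\end{equation}
Also $|v_h|\leq CM(1+y)$ and $v_h\to v$ almost everywhere. Finally $u_h-u\to0$ and $\omega_h-\omega\to0$ in $L^2((0,T)\times\Pi)$, since $\omega_h=S^-\omega+(\sigma+h)^{-1}e^{-y/h}u|_{y=0}$.

\begin{lemma}\label{comm}
Let $Q_h:=\pa_tu_h+u_h\pa_xu_h+v_h\omega_h-UU'$. Then
$$
Q_h=\pa_y\omega_h+R_h,\qquad \frac{R_h}{1+y}\to0\quad\text{in }L^2((0,T)\times\Pi).
$$
\end{lemma}

\begin{proof}
Take $\varphi=K^+(y,\cdot)$ in \eqref{column}, and note that $\pa_xu_h=\int\pa_{y'}K^+v\,dy'$. We obtain $R_h=\tilde R_h+UU'(S^+1-1)$, where
$$
\tilde R_h(y)=\int\pa_{y'}K^+(y,y')\big(u_h(y)-u(y')\big)v(y')\,dy'+v_h\omega_h-2S^+(v\omega).
$$
The term $UU'(S^+1-1)$ is $O(\sqrt h)$ in $L^2$. Fix $(t,x)$ and $v$, and regard $\tilde R_h$ as a linear function of $u\in\R+H^1(\R_+)$, with $u(0)=0$ if $\sigma=0$. We have
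$$
h|\pa_{y'}K^+|+|K^\pm|\leq Ch^{-1}e^{-|y-y'|/h},\qquad \|u_h-u\|_{L^2}\leq Ch\|u\|_{\R+H^1},
$$
where Hardy's inequality is used if $\sigma=0$. Writing $u(y)-u(y')$ as an integral of $\omega$, Young's inequality gives
\begin{equation}\label{commb}
\|\tilde R_h/(1+y)\|_{L^2}\leq CM\|u\|_{\R+H^1}.
\end{equation}
Suppose that $u$ is smooth and constant for large $y$. Then $|\tilde R_h|\leq Ce^{-y/2}$ uniformly in $h$. At each Lebesgue point $y>0$ of $v$, the three terms of $\tilde R_h$ tend to $v\omega$, $v\omega$ and $-2v\omega$. So $\tilde R_h\to0$ in $L^2$. By \eqref{commb} and density, $\tilde R_h/(1+y)\to0$ in $L^2$ for every $u$. Dominated convergence in $(t,x)$ concludes the proof.
\end{proof}

The same choice of $\varphi$ shows that $\pa_tu_h$, and hence $Q_h$, is locally square integrable with values in $H^1_y$. Differentiating the definition of $Q_h$ gives $(\pa_t+u_h\pa_x+v_h\pa_y)\omega_h=\pa_yQ_h$. Introduce
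$$
\mc L=u\,\pa_x+UU'\,\pa_u,\qquad \chi(y)=(1+y/L)^{-4},\quad L\geq1 .
$$
The operator $\mc L$ acts on functions of the independent variables $(x,u)$. It generates the motion of a particle in the pressure field $-U^2/2$. The weight satisfies
\begin{equation}\label{weight}
|\chi'|\leq\frac4L\chi,\qquad |\chi'|(|v|+|v_h|)\leq CM\frac{1+y}{L+y}\chi .
\end{equation}
For a function $F(x,u,\omega)$ evaluated at $(x,u_h,\omega_h)$, the chain rule gives
\begin{equation}\label{chain}
\ddt\iint\chi F=\iint\chi\big(\mc LF+F_uQ_h+F_\omega\pa_yQ_h\big)+\iint\chi'v_hF+\int v_hF|_{y=0}\,dx .
\end{equation}
If $F=g(x,u)$, then by \eqref{bch} and an integration by parts the last term is
\begin{equation}\label{wallg}
\int v_hg|_{y=0}\,dx=h^2\int\!\!\int_0^{\tau_h}g_x(x,\sigma s)\,ds\,dx .
\end{equation}

\subsection{Two sign constraints}

\begin{lemma}[No overshoot]\label{over}
If $|u_0|\leq|U|$, then $|u|\leq|U|$ and $|u_h|\leq|U|$.
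\end{lemma}

\begin{proof}
Apply \eqref{chain} to $g=(|u|-|U|)_+^2$, which vanishes at $t=0$. This function is convex in $u$ and satisfies $|\mc Lg|\leq2\|U'\|_\infty g$, $|g_u|=2\sqrt g$ and $g_u\omega_h\geq0$ at $y=0$. Hence
$$
\int\chi g_u\pa_y\omega_h\,dy\leq-\int\chi'g_u\omega_h\,dy\leq\int\chi g\,dy+CL^{-2}\int\omega_h^2\,dy.
$$
The term \eqref{wallg} vanishes if $\sigma=0$, and is at most $Ch^2\sigma^{-1}\int u_h^2|_{y=0}$ otherwise. Letting $h\to0$, we find
$$
\iint\chi g(t)\leq C_M\int_0^t\!\!\iint\chi g+CL^{-2}\|\omega\|_{L^2}^2 .
$$
Gronwall's lemma and $L\to\infty$ give $g=0$. The bound on $u_h$ follows from $K^+\geq0$ and $S^+1\leq1$.
\end{proof}

\begin{lemma}[No back-flow under a favourable pressure]\label{barrier}
For almost every $x$ such that $UU'(x)\geq0$ and $u_0(x,\cdot)\geq0$, we have $u(t,x,\cdot)\geq0$ for all $t$.
\end{lemma}

\begin{proof}
Let $q=u_-$ and $\rho=e^{-\lambda(t)(1+y)^2}$, and test \eqref{column} with $-\rho q$. The source and the boundary term have a good sign, so
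$$
\frac12\ddt\int\rho q^2+\int\rho q_y^2\leq\int\Big(\frac12\rho_tq^2+|\rho_y|q|q_y|+|v|\big(|\rho_y|q^2+3\rho q|q_y|\big)\Big).
$$
By Young's inequality,
$$
\ddt\int\rho q^2\leq\big(-\lambda'+C(\lambda+M)^2\big)\int(1+y)^2\rho q^2.
$$
Take $\lambda=1+t/t_M$ with $t_M^{-1}=C(2+M)^2$. Then $q=0$ on $[0,t_M]$, and we repeat the argument.
\end{proof}

From now on \underline{we assume \eqref{rear}}, and we let $I=(x_-,x_+)$ be the largest interval ending at $x_+$ on which $U>0$. Our assumption on the datum is
\begin{equation}\label{data}
|u_0|\leq|U|,\qquad u_0\geq0\ \text{ where }x\in I\text{ and }U'\geq0,\qquad \int_I\int_0^\infty\Big(1-\frac{u_0}U\Big)dy\,dx\leq m .
\end{equation}
The impulsive start $u_0=U$ satisfies it with $m=0$.

The rescaling $u\mapsto\lambda u(t,x/\lambda,y)$, $U\mapsto\lambda U(x/\lambda)$ preserves \eqref{prandtl}, so in our study of \eqref{prandtl} we may assume $|U|\leq1/2$. By Lemma \ref{over}, $u_h$ vanishes identically on the lines $x=x_\pm$. Hence \eqref{chain} and \eqref{wallg} remain true with $x$ restricted to $I$. Until the end of Section \ref{secrear}, $\iint$ denotes the integral over $I\times\R_+$. Constants $C,c>0$ depend only on $U,\sigma,m$ unless a subscript says otherwise. In particular they do not depend on $M$ or $T$.

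\section{A Fisher information for the boundary layer}\label{sec3}

On $I$, define the velocity defect and the Bernoulli defect
$$
w=U-u,\qquad H=\tfrac12(U^2-u^2).
$$
They satisfy
$$
0\leq H\leq Uw\leq w\leq 2U\leq1,\qquad \mc LH=0,\qquad \mc Lw=-U'w .
$$
We will estimate $\iint\omega^2/H$. For $\eta\in(0,1]$ let
$$
k=H+\eta,\qquad k_0=\tfrac12U^2+\eta,\qquad \xi=\frac\omega{\sqrt k},\qquad A=\sqrt k\,\pa_y\Big(\frac\omega k\Big)=\frac{\pa_y\omega+u\xi^2}{\sqrt k}.
$$
Write $\tau$ and $\xi_0$ for the values of $\omega$ and $\xi$ at $y=0$, and set
\begin{gather*}
B=\int_0^\tau\frac{2\sigma s\,ds}{k(x,\sigma s)},\qquad d_\eta=\int_0^\infty(2A^2+\xi^4)\,dy+\sigma\xi_0^4,\\
\mc F_\eta=\iint\xi^2+\int_IB\,dx,\qquad \mc D_\eta=\int_Id_\eta\,dx .
\end{gather*}
Here $k(x,u)$ is viewed as a function of $(x,u)$. It decreases with $|u|$, so $0\leq B\leq\sigma\xi_0^2$.

For any profile with $w\in H^2(\R_+)$, $|u|\leq U$ and $u|_{y=0}=\sigma\tau$, we have
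\begin{equation}\label{trace}
|\pa_y\omega|^2\leq4k_0(A^2+\xi^4),\qquad k_0^{-3/2}|\tau|^3\leq|\xi_0|^3\leq Cd_\eta .
\end{equation}
The first two inequalities follow from the definitions. For the third, note that $|\tau|^3\leq3\int\omega^2|\pa_y\omega|\leq Ck_0^{3/2}d_\eta$. This suffices if $k\geq k_0/2$ at the wall. Otherwise $\sigma^2\tau^2>k_0\geq k$ there, so $\sigma|\xi_0|\geq1$ and $|\xi_0|^3\leq\sigma\xi_0^4$.

\subsection{The dissipation inequality}

\begin{prop}\label{fisher}
Let $u$ be a solution satisfying \eqref{data}, and let $\theta(t)=\min\{t,1\}^{3/2}$. Then $\pa_y\omega\in L^2((t_0,T)\times I\times\R_+)$ for every $t_0>0$, and $u|_{y=0}=\sigma\tau$. For every $\eta\in(0,1]$ and almost every $t$,
\begin{equation}\label{fish}
\theta(t)\mc F_\eta(t)+\frac12\int_0^t\theta\,\mc D_\eta\leq\int_0^t\theta'\mc F_\eta+Ct .
\end{equation}
\end{prop}

\begin{proof}
We apply \eqref{chain} to $F=\omega^2/k$, for which $\mc LF=0$. Until the last step all quantities are those of $u_h$, and we drop the index $h$ except in $v_h$. An integration by parts gives
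\begin{equation}\label{f1}
\ddt\iint\chi F=\iint\chi Q\,(F_u-\pa_yF_\omega)+\iint\chi'(v_hF-QF_\omega)+\int_I(v_hF-QF_\omega)|_{y=0}.
\end{equation}

\emph{The bulk term.} We have $F_u-\pa_yF_\omega=-2\omega_y/k-u\omega^2/k^2$. Since $k_y=-u\omega$,
$$
\pa_y\Big(\frac{u\omega^3}{k^2}\Big)=\frac{\omega^4}{k^2}+\frac{3u\omega^2\omega_y}{k^2}+\frac{2u^2\omega^4}{k^3},\qquad
2A^2=\frac{2\omega_y^2}k+\frac{4u\omega^2\omega_y}{k^2}+\frac{2u^2\omega^4}{k^3}.
$$
Therefore
\begin{equation}\label{square}
\omega_y\,(F_u-\pa_yF_\omega)=-(2A^2+\xi^4)+\pa_y\Big(\frac{u\omega^3}{k^2}\Big).
\end{equation}
After integration, the last term produces $-\sigma\xi_0^4$ at the wall and a term containing $\chi'$. The remaining part of $Q=\omega_y+R$ contributes at most $C_\eta\iint\chi|R|(|A|+\xi^2)$.

\emph{The wall term.} By \eqref{bch}, $Q=\sigma\tau_t+\sigma^2\tau\tau_x+v_h\tau-UU'$ and $v_h=-h^2\tau_x$ at $y=0$. Hence
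$$
(v_hF-QF_\omega)|_{y=0}=-\pa_tB-(2\sigma^2-h^2)\frac{\tau^2\tau_x}k+\frac{2UU'\tau}k .
$$
In the integrals over $s$ below, $k$ means $k(x,\sigma s)$. Integrating by parts in $x$ and in $s$ respectively,
$$
\int_I\frac{\tau^2\tau_x}k\,dx=\int_IUU'\int_0^\tau\frac{s^2}{k^2}\,ds\,dx,\qquad
\sigma^2\int_0^\tau\frac{s^2}{k^2}\,ds=\frac\tau{k(x,\sigma\tau)}-\int_0^\tau\frac{ds}k .
$$
So the last term of \eqref{f1} equals
$$
-\ddt\int_IB+2\int_IUU'\int_0^\tau\frac{ds}k\,dx+h^2\int_IUU'\int_0^\tau\frac{s^2}{k^2}\,ds\,dx .
$$
Since $\sigma|\tau|\leq U$, for $|s|\leq|\tau|$ we have both $k(x,\sigma s)\geq k(x,\sigma\tau)$ and $k(x,\sigma s)\geq\frac12U^2(1-s^2/\tau^2)$. Using the geometric mean of these bounds,
$$
U\Big|\int_0^\tau\frac{ds}k\Big|\leq\frac\pi{\sqrt2}|\xi_0| .
$$
The wall term is thus at most $-\ddt\int_IB+\int_I\big(C|\xi_0|+C_\eta h^2|\xi_0|^3\big)$.

\emph{Conclusion.} Let $\mc F^{h,L}$, $d^{h,L}$, $\mc D^{h,L}$ be the quantities defined above, computed for $u_h$ with the weight $\chi$ in the $y$-integrals. The proof of \eqref{trace} gives
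$$
|\xi_0|^3\leq Cd^{h,L}+C_\eta L^{-1}\int\chi|\omega|^3dy .
$$
By \eqref{weight}, this last integral and all the terms containing $\chi'$ contribute at most
$$
\frac{C_\eta}L\iint\chi(A^2+\xi^4+R^2)+C_{\eta,M}\iint\frac{1+y}{L+y}\,\omega^2 .
$$
By Young's inequality, for $L$ large and $h$ small depending on $\eta$,
$$
\ddt\mc F^{h,L}+\frac12\mc D^{h,L}\leq C+C_{\eta,M}\iint\Big(\chi R_h^2+\frac{1+y}{L+y}\,\omega_h^2\Big).
$$
Multiply by $\theta$ and integrate in time. As $h\to0$ the right-hand side converges, by Lemma \ref{comm} and the strong convergence of $u_h$ in $L^2_{t,x}H^1_y$. Here we use that $B$ is a bounded continuous function of $(x,u|_{y=0})$ if $\sigma>0$, and $B=0$ if $\sigma=0$.

By \eqref{trace}, $\pa_y\omega_h$ is then locally bounded in $L^2$ for $t>0$, up to $y=0$. So $\pa_y\omega_h\rightharpoonup\pa_y\omega$, and $\tau_h\to\tau$ strongly by interpolation. The boundary condition passes to the limit, and the left-hand side is lower semicontinuous. Finally we let $L\to\infty$, using monotone and dominated convergence.
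\end{proof}

By \eqref{fish}, \eqref{trace} and H\"older's inequality, $\tau\in L^1((0,T)\times I)$.

\begin{lemma}[Balance laws]\label{balance}
We have $Uw\in L^\infty(0,T;L^1(I\times\R_+))$. Let $g(x,u)$ be $C^2$ on $\{x\in\overline I,\ |u|\leq U\}$, with $|g|+|\mc Lg|\leq C_gUw$. Then $\iint g$ is absolutely continuous on $[0,T]$, and
\begin{equation}\label{bal}
\ddt\iint g=\iint\big(\mc Lg-g_{uu}\omega^2\big)-\int_Ig_u|_{y=0}\,\tau\,dx .
\end{equation}
\end{lemma}

\begin{proof}
Let $h\to0$ in \eqref{chain} with $F=g$, for positive times. The term \eqref{wallg} is $O(h)$, because $|\tau_h|\leq C/h$. Integrating $\chi g_u\pa_y\omega$ by parts, we obtain
$$
\ddt\iint\chi g=\iint\chi\big(\mc Lg-g_{uu}\omega^2\big)-\int_Ig_u|_{y=0}\tau+\iint\chi'(vg-g_u\omega).
$$
This can be integrated from $t=0$, since $u$ is bounded and continuous in time with values in $L^2_{\rm loc}$. The term $\iint\chi'g_u\omega$ is $O(L^{-1/2}\|\omega(t)\|_{L^2})$.

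First take $g=Uw$, for which $\mc Lg=-U'w^2$. By \eqref{weight} and Gronwall's lemma, $\iint\chi Uw$ is bounded uniformly in $L$ and $t$. This is the first claim. For general $g$ we may now let $L\to\infty$ by dominated convergence.
\end{proof}

\subsection{Estimates independent of the normal velocity}

\begin{lemma}\label{nash}
Let $\mu\in[0,1]$ and $n_\eta=k_0^{-1}\int Uw\,dy$. For almost every $(t,x)$,
\begin{align}
U\int k^\mu\xi^2\,dy&\leq k_0^\mu|\tau|+C\Big(d_\eta\int Hk^{2\mu}\,dy\Big)^{1/2},\label{n1}\\
\int\xi^2\,dy&\leq C\big(d_\eta^{1/3}+(d_\eta n_\eta)^{1/2}\big).\label{n2}
\end{align}
\end{lemma}

\begin{proof}
Let $\Gamma=\int_0^H(s+\eta)^\mu ds\leq Hk^\mu$, so that $\pa_y\Gamma=-k^\mu u\omega$. Then
$$
\int k^\mu u^2\xi^2=-\int\pa_y\Gamma\,\frac{u\omega}k\leq k_0^\mu U|\tau|+\int Hk^\mu\Big(\xi^2+\frac{U|A|}{\sqrt k}\Big).
$$
Add $2\int Hk^\mu\xi^2$ to both sides, and use $u^2+2H=U^2$, $H\leq U\sqrt H$ and $H\leq\sqrt{Hk}$. The Cauchy-Schwarz inequality gives \eqref{n1}.

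Next, $k_0\xi^2\leq\frac12U^2\xi^2+\omega^2$, and
$$
\int\omega^2=w|_{y=0}\,\tau+\int w\,\pa_y\omega\leq2U|\tau|+(2k_0n_\eta)^{1/2}\|\pa_y\omega\|_{L^2_y}.
$$
Combine this with \eqref{n1} for $\mu=0$, with $\int H\leq k_0n_\eta$ and with \eqref{trace}. We obtain \eqref{n2}.
\end{proof}

\begin{prop}\label{uniform}
Let $T\geq1$, $d=\liminf_{j\to\infty}d_{1/j}$ and $\mc D=\int_Id\,dx$. For $1\leq t\leq T$,
\begin{equation}\label{unif}
\int_1^t\mc D\leq Ct,\qquad \iint H(t)\leq Ct^2,\qquad \iint Uw(t)\leq Ce^{4\|U'\|_\infty t}.
\end{equation}
Moreover, for $\mu\in(0,1]$ and almost every $(t,x)$,
\begin{gather}
\|\pa_y\omega\|_{L^2_y}^2+|\tau|^3\leq Cd,\label{pal}\\
\int_{\{w>0\}}u_+w^{\mu-1}\omega^2\,dy\leq Cd^{1/3}+C\Big(d\int Hw^\mu\,dy\Big)^{1/2}.\label{dilute}
\end{gather}
\end{prop}

\begin{proof}
Let $N_\eta=\int_In_\eta\,dx$, so that $N_\eta(0)\leq2m$. The function $g=Uw/k_0$ is linear in $u$, and $|\mc Lg|\leq4\|U'\|_\infty g$. By \eqref{bal} and \eqref{trace},
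\begin{equation}\label{Nest}
N_\eta'\leq4\|U'\|_\infty N_\eta+C\mc D_\eta^{1/3}.
\end{equation}
By \eqref{n2} and $B\leq\sigma\xi_0^2$, we have $\mc F_\eta\leq C+C\big((1+N_\eta)\mc D_\eta\big)^{1/2}$. For $0<t<1$, Young's inequality therefore gives
$$
\theta'\mc F_\eta\leq\tfrac18\theta\mc D_\eta+Ct^{-1/2}(1+N_\eta),\qquad C\mc D_\eta^{1/3}\leq\tfrac18\theta\mc D_\eta+C't^{-3/4}.
$$
Adding the integral of \eqref{Nest} to \eqref{fish}, we find for $t\leq1$
$$
N_\eta(t)+\frac14\int_0^t\theta\mc D_\eta\leq C+C\int_0^ts^{-1/2}N_\eta(s)\,ds .
$$
So $N_\eta\leq C$ on $[0,1]$ and $\int_0^1\theta'\mc F_\eta\leq C$, uniformly in $\eta$. For almost every $t\geq1$, \eqref{fish} now reads
$$
\mc F_\eta(t)+\frac12\int_1^t\mc D_\eta\leq Ct .
$$
Fatou's lemma gives the first bound in \eqref{unif}. The third follows from \eqref{Nest} with $\eta=1$. For the second, \eqref{bal} gives
$$
\ddt\iint H=\iint\omega^2+\sigma\int_I\tau^2\leq2\mc F_1+C\leq Ct,
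$$
where we used $\sigma|\tau|\leq U$.

Inequality \eqref{pal} follows from \eqref{trace}. Since $H/U\leq w\leq1$, we have $u_+w^{\mu-1}\leq U^{2-\mu}H^{\mu-1}$ where $u>0$ and $w>0$. Multiply \eqref{n1} by $U^{1-\mu}$ and let $\eta=1/j\to0$. Using $(H/U)^{2\mu}\leq w^\mu$ and Fatou's lemma, we obtain \eqref{dilute}.
\end{proof}

\section{Breakdown with a viscosity-dependent Navier boundary condition}\label{sec4}

We can now state the main results. The first concerns the Prandtl equations.

\begin{theorem}\label{mainP}
Let $U\in C^\infty(\T)$ satisfy \eqref{rear}, and let $\sigma,m\in[0,\infty)$. There is a time $T_*=T_*(U,\sigma,m)<\infty$ with the following property. For every datum satisfying \eqref{data}, the system \eqref{prandtl} has no solution on $[0,T_*]$ in the sense of Definition \ref{def}.
\end{theorem}

In particular no classical solution of finite energy can keep $\pa_xu$ bounded up to time $T_*$. When $\sigma=0$, such solutions do exist for a short time for compatible analytic data \cite{sc,kv}. The equations are linearly ill-posed in Sobolev spaces \cite{gvd}, so a smooth solution might lose regularity for other reasons before $T_*$. The theorem also excludes every weak continuation of it with $|v|\lesssim1+y$.

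For the second result, let $\mbf u^E$ be a smooth steady solution of the Euler equations in $\Omega$, tangent to $\pa\Omega$. We assume that it is bounded with all its derivatives and that $\nabla\mbf u^E\in L^2$. By a solution of \eqref{ns} we mean the usual weak solution with $\mbf u^\nu-\mbf u^E\in L^\infty_tL^2\cap L^2_tH^1$ on bounded time intervals.

\begin{theorem}\label{mainNS}
Suppose that the tangential velocity $U$ of $\mbf u^E$ satisfies \eqref{rear} on some component of $\pa\Omega$. Let $\ell_\nu/\sqrt\nu\to\sigma\in[0,\infty)$ and $T_*=T_*(U,\sigma,0)$. Let $\mbf u^\nu$ be solutions of \eqref{ns} such that
$$
\|\mbf u^\nu(0)-\mbf u^E\|_{L^2(\Omega)}=o(\nu^{1/4}).
$$
Then
\begin{equation}\label{erupt}
\lim_{\nu\to0}\ \operatorname*{ess\,sup}_{0<t<T_*,\ r<r_0}\ \frac{|\mbf u^\nu\cdot\mbf n|}{\sqrt\nu+r}=+\infty .
\end{equation}
\end{theorem}

\begin{remark}
Both theorems apply to the impulsively started cylinder, where $U=2\sin x$ and $x_+=\pi$. By incompressibility, \eqref{erupt} implies that $\|\pa_x(\mbf u^\nu\cdot\mbf t)\|_{L^\infty}\to\infty$ on the same set. This contrasts with the case of a fixed slip length, where tangential derivatives are bounded uniformly in $\nu$ for a short time \cite{mr}.
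\end{remark}

\subsection{General strategy}

Without viscosity, $H$ is constant along particle paths. A particle with $H>0$ cannot reach $x_+$. It turns around, and the pressure accelerates it upstream. Lemma \ref{barrier} forbids it to enter the region where $U'>0$, so it must be stopped by viscosity. By \eqref{unif}, viscosity can stop only a bounded amount of fluid per unit time. We prove this in Section \ref{secback}.

On the other hand, the amount of fluid with $H\gtrsim\eps$ which arrives near $x_+$, or is created there, is at least of order $|\log\eps|^{1/2}$ per unit time. For small $\eps$ this exceeds the amount which can return. The excess accumulates near $x_+$, where $w$ grows exponentially along particle paths. Viscosity could offset this growth only by spreading the defect over more and more fluid, and \eqref{dilute} rules this out. In Section \ref{secrear} we obtain in this way a quantity which grows exponentially but is bounded by $\eps^{-1}\iint H\lesssim t^2$. Theorem \ref{mainNS} then follows by compactness.

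Let $u$ be a solution on $[0,T]$ satisfying \eqref{data}, with $T\geq4$. We have to bound $T$ in terms of $U,\sigma,m$. Fix $x_0\in I$ and $c_0\in(0,1]$ such that $U'\leq-c_0$ on $[x_0,x_+]$. Fix also three compact intervals $J_0,J,J'$, each contained in the interior of the next, with $J'\subset(x_0,x_+)$. On $J'$ we have $U\geq c_1$ and $-UU'\geq c_2$, for some $c_1,c_2>0$.

\subsection{The reversed flow is bounded}\label{secback}

\begin{prop}\label{back}
Let $\mc R(t)=\int_J\int_0^\infty u_-\,dy\,dx$. Then $\int_1^t\mc R\leq Ct$ for $1\leq t\leq T/2$.
\end{prop}

\begin{proof}
Let $\kappa_0:\overline I\to[-1,1]$ be smooth, equal to $1$ on $J$ and to $-1$ outside $J'$. For a small $\delta>0$, set
$$
\lambda=8\|U'\|_\infty,\qquad \alpha=\lambda/\delta,\qquad \kappa=\delta\kappa_0,\qquad z=(\kappa-u)_+,\qquad g=e^{-\alpha x}z^3 .
$$
Since $u=\kappa-z$ where $z>0$,
$$
\mc Lg=e^{-\alpha x}\Big(\alpha z^4-(\alpha\kappa+3\kappa')z^3+3(\kappa\kappa'-UU')z^2\Big).
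$$
We claim that, on the solution,
\begin{equation}\label{Lg}
\mc Lg\geq e^{-\alpha x}\Big(\frac\alpha2z^4+\lambda z^3\Big)\qquad\text{almost everywhere.}
\end{equation}
Outside $J'$ we have $-\alpha\kappa=\lambda$ and $\kappa'=0$. If $z>0$ there, then $u<0$, so $U'<0$ by Lemma \ref{barrier}, and \eqref{Lg} holds. On $J'$, for $\delta$ small, we have $\alpha\kappa+3\kappa'\leq2\lambda$ and $\kappa\kappa'-UU'\geq c_2/2$, and also
$$
\frac\alpha2z^4+\frac32c_2z^2\geq\sqrt{3\alpha c_2}\,z^3\geq3\lambda z^3 .
$$
This proves \eqref{Lg}. We fix such a $\delta\leq c_1/2$.

Where $z>0$ we have $U\geq\delta$ and $w\geq\delta$, so Lemma \ref{balance} applies to $g$. The viscous terms in \eqref{bal} add up to $\iint g_u\pa_y\omega$, and
$$
|g_u\pa_y\omega|\leq\frac\alpha2e^{-\alpha x}z^4+C|\pa_y\omega|^2 .
$$
Hence $Z=\iint g$ satisfies $Z'\geq\lambda Z-C\mc D$, by \eqref{pal}. Also $Z(T)\leq C\iint Uw(T)\leq Ce^{\lambda T/2}$ by \eqref{unif}. Integrating backwards from $T$, we obtain for $1\leq t\leq T/2$
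$$
Z(t)\leq C+C\int_t^Te^{-\lambda(s-t)}\mc D(s)\,ds .
$$
The first bound in \eqref{unif} now gives $\int_1^tZ\leq Ct$. Finally $\mc R\leq CZ$, because $z\geq\delta$ at the points of $J\times\R_+$ where $u<0$.
\end{proof}

\subsection{Growth near the rear stagnation point}\label{secrear}

For small $\eps>0$ and $\mu>0$, let
$$
\Lambda=\log\frac1\eps,\qquad G(H)=\frac1\Lambda\log\Big(1+\frac H\eps\Big),\qquad \mu\leq\frac1\Lambda\leq\frac12 .
$$
The function $G$ is concave. On the range of $H$ it satisfies
\begin{equation}\label{G}
0\leq G\leq\min\{1,H/\eps\},\qquad 0\leq G'\leq1/\eps,\qquad H\leq2\Lambda G .
\end{equation}
In this subsection $C$ and $c$ are independent of $\eps$ and $\mu$.

\begin{lemma}\label{tail}
For $\eps$ small and almost every $(t,x)\in(1,T)\times J_0$,
$$
\int_0^\infty\big(u_+G+u^2|G''|\omega^2\big)w^\mu\,dy\geq c\big(\sqrt\Lambda-d\big).
$$
\end{lemma}

\begin{proof}
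The profile $y\mapsto u$ is continuous and tends to $U$. Let $u_1=(U^2-2\eps^{1/4})^{1/2}$, which is at least $c_1/2$ for small $\eps$.

Suppose first that $u\leq u_1$ somewhere. Let $y_1$ be the last point where $u=u_1$, and let $y_2$ be the first point after it where $H=\eps^{1/2}$. On $[y_1,y_2]$ we have
$$
u\geq c_1/2,\qquad G\geq1/2,\qquad w^\mu\geq H^\mu\geq\eps^{\mu/2}\geq1/2 .
$$
Moreover $u^2|G''|\omega^2=\Lambda^{-1}|\pa_y\log(H+\eps)|^2$, and $\log(H+\eps)$ varies by at least $\Lambda/5$ over this interval. By the Cauchy-Schwarz inequality, the integral is at least
$$
c(y_2-y_1)+\frac{c\Lambda}{y_2-y_1}\geq c\sqrt\Lambda .
$$

Suppose instead that $u>u_1$ everywhere. Then $\sigma>0$, $\tau\geq c_1/(2\sigma)$ and $0\leq w\leq C\eps^{1/4}$. Averaging $\omega$ over $(0,s)$ gives
$$
\tau\leq C\eps^{1/4}s^{-1}+\sqrt s\,\|\pa_y\omega\|_{L^2_y}\qquad\text{for all }s>0 .
$$
Choose $s=2C\eps^{1/4}/\tau$. By \eqref{pal}, $d\geq c\eps^{-1/4}\geq\sqrt\Lambda$, and the inequality is trivial.
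\end{proof}

Let $\zeta:\overline I\to[0,1]$ be smooth and non-decreasing, equal to $0$ to the left of $J$ and to $1$ to the right of $J$, with $\zeta,\zeta'\geq c$ on $J_0$. Define
$$
\mc M(t)=\iint\zeta(x)\,G(H)\,w^\mu .
$$

\begin{prop}\label{growth}
For every small $\eps$ there is $\mu>0$, depending only on $\eps,U,\sigma,m$, such that in the sense of distributions on $(1,T)$
\begin{equation}\label{Mineq}
\mc M'\geq\frac{c_0\mu}2\mc M+c_3\sqrt\Lambda-C_3(1+\mc D+\mc R).
\end{equation}
The constants $c_3,C_3>0$ do not depend on $\eps$.
\end{prop}

\begin{proof}
Apply \eqref{bal} to $g=\zeta G(H)\phi(w)$, where $\phi(w)=(w+\eps')^\mu$ and $\eps'>0$. Since $G$ and $\phi$ are increasing and concave,
\begin{align*}
\mc Lg&=\zeta'uG\phi-\zeta U'Gw\phi',\\
-g_{uu}&=\zeta\big((G'-u^2G'')\phi-2uG'\phi'-G\phi''\big)\geq\zeta u^2|G''|\phi-\frac{2\mu}\eps\zeta u_+w^{\mu-1},\\
-g_u|_{y=0}\,\tau&=\zeta\big(\sigma\tau^2G'\phi+G\phi'\tau\big)\geq-\frac\mu\eps|\tau| .
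\end{align*}
In the last line we used $G\leq w/\eps$. Note that $\omega=0$ on $\{w=0\}$, and that $-U'\geq c_0$ on the support of $\zeta$. Letting $\eps'\to0$, we obtain
\begin{align*}
\mc M'\geq{}&c_0\mu\mc M+\iint\big(\zeta'u_+G+\zeta u^2|G''|\omega^2\big)w^\mu-C\mc R\\
&-\frac{2\mu}\eps\iint_{\{w>0\}}\zeta u_+w^{\mu-1}\omega^2-\frac\mu\eps\int_I|\tau| .
\end{align*}
By Lemma \ref{tail}, the first integral is at least $c_3\sqrt\Lambda-C\mc D$. By \eqref{dilute}, \eqref{pal} and \eqref{G}, the two terms on the second line are bounded in absolute value by
$$
\frac{C\mu}\eps\Big(\mc D^{1/3}+(\Lambda\mc M\mc D)^{1/2}\Big)\leq\frac{c_0\mu}2\mc M+C_\eps\mu(1+\mc D).
$$
It remains to choose $\mu\leq1/\Lambda$ such that $C_\eps\mu\leq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainP}]
Let $f=1+\mc D+\mc R$. By \eqref{unif} and Proposition \ref{back}, $\int_1^tf\leq C_4t$ for $1\leq t\leq T/2$. Fix $\eps$ so small that
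$$
c_3\sqrt\Lambda\geq3C_3C_4+2 .
$$
Take $\mu$ from Proposition \ref{growth}, and let $\beta=c_0\mu/2\leq1/4$. For $2\leq t\leq T/2$ we have $\int_1^te^{-\beta s}ds\geq1/2$, and an integration by parts gives
$$
\int_1^te^{-\beta s}f\,ds\leq C_4\Big(1+\int_1^te^{-\beta s}ds\Big)\leq3C_4\int_1^te^{-\beta s}ds .
$$
Multiplying \eqref{Mineq} by $e^{-\beta t}$ and integrating, we find $\mc M(t)\geq e^{\beta t}$. On the other hand $\mc M\leq\eps^{-1}\iint H$. By \eqref{unif},
$$
e^{\beta T/2}\leq C\eps^{-1}T^2 .
$$
All the constants in this inequality depend only on $U,\sigma,m$. It fails for large $T$, which proves the theorem.
\end{proof}

\subsection{Energy estimates}

We turn to Theorem \ref{mainNS}. If \eqref{erupt} fails, then \eqref{attached} holds on $(0,T_*)\times\{r<r_0\}$, for some $M$ and along a sequence $\nu\to0$. We will construct from this a solution of \eqref{prandtl} on $[0,T_*]$ with datum $U$. Constants may now depend on $M$ and $T_*$. Terms containing $1/\ell_\nu$ are omitted when $\ell_\nu=0$.

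Near each component of $\pa\Omega$, write $\mbf u^E=\nabla^\perp\psi^E$ with $\psi^E=0$ on that component. Let $\varsigma$ be smooth, equal to $0$ near $0$ and to $1$ on $[1,\infty)$. Following \cite{kato}, set $\mbf u^a=\nabla^\perp\big(\psi^E\varsigma(r/\sqrt\nu)\big)$ for $r\leq\sqrt\nu$, and $\mbf u^a=\mbf u^E$ elsewhere. Then $\mbf u^a$ vanishes near $\pa\Omega$, and for $r\leq\sqrt\nu$
$$
|\mbf u^a|+|\pa_x\mbf u^a|\leq C,\qquad|\mbf u^a\cdot\mbf n|\leq C\sqrt\nu,\qquad|\pa_r\mbf u^a|\leq C/\sqrt\nu .
$$
Therefore $\mbf e=\mbf u^a\cdot\nabla\mbf u^a-\mbf u^E\cdot\nabla\mbf u^E$ is bounded and supported in $\{r\leq\sqrt\nu\}$. The difference $\mbf w=\mbf u^\nu-\mbf u^a$ satisfies
$$
\frac12\ddt\|\mbf w\|_{L^2}^2+\nu\|\nabla\mbf w\|_{L^2}^2+\frac\nu{\ell_\nu}\int_{\pa\Omega}|\mbf w|^2
=-\int_\Omega(\mbf w\cdot\nabla\mbf u^a+\mbf e)\cdot\mbf w-\nu\int_\Omega\nabla\mbf u^a:\nabla\mbf w .
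$$
By \eqref{attached}, $(\mbf w\cdot\mbf n)\pa_r\mbf u^a$ is bounded in $\{r\leq\sqrt\nu\}$. So the right-hand side is at most
$$
C\|\mbf w\|_{L^2}^2+C\sqrt\nu+\frac\nu2\|\nabla\mbf w\|_{L^2}^2 .
$$
Since $\|\mbf w(0)\|_{L^2}\leq C\nu^{1/4}$, Gronwall's lemma gives
\begin{equation}\label{energy}
\sup_{t\leq T_*}\|\mbf u^\nu-\mbf u^E\|_{L^2}^2+\nu\int_0^{T_*}\|\nabla\mbf u^\nu\|_{L^2}^2+\frac\nu{\ell_\nu}\int_0^{T_*}\!\!\int_{\pa\Omega}|\mbf u^\nu|^2\leq C\sqrt\nu .
\end{equation}

\subsection{Passage to the limit}

Consider the boundary component on which \eqref{rear} holds. Let $j=1+O(r)$ be the Jacobian of the coordinates $(x,r)$. For $y=r/\sqrt\nu<r_0/\sqrt\nu$, define
$$
u^\nu=\mbf u^\nu\cdot\mbf t,\qquad v^\nu=\nu^{-1/2}j\,\mbf u^\nu\cdot\mbf n .
$$
Then $v^\nu=-\pa_x\int_0^yu^\nu$ exactly, and $|v^\nu|\leq C(1+y)$. By \eqref{energy}, in the variables $(t,x,y)$:
\begin{itemize}
\item $u^\nu-\mbf u^E\cdot\mbf t$ is bounded in $L^\infty_tL^2_{x,y}$, and tends to $0$ in $L^2$ at $t=0$;
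\item $\sqrt\nu\,\nabla\mbf u^\nu$, and in particular $\pa_yu^\nu$, is bounded in $L^2_{t,x,y}$;
\item $\|u^\nu|_{y=0}\|_{L^2_{t,x}}^2\leq C\ell_\nu/\sqrt\nu$.
\end{itemize}
Note also that $\mbf u^E\cdot\mbf t\to U$ locally uniformly in these variables.

Let $\varphi$ be a test function as in Definition \ref{def} with $\int_0^\infty\varphi\,dy=0$, and let $\Phi=\int_0^y\varphi$. The field $\varphi\,\mbf t-\sqrt\nu j^{-1}\pa_x\Phi\,\mbf n$ is divergence-free and tangent to $\pa\Omega$. It vanishes on $\pa\Omega$ if $\sigma=0$. We use it as a test function in \eqref{ns} and divide by $\sqrt\nu$. We have $\mbf u^\nu\cdot\nabla=j^{-1}(u^\nu\pa_x+v^\nu\pa_y)$, and every term involving a normal component or the curvature carries a factor $\sqrt\nu$. The bounds above give
\begin{multline}\label{scaled}
\iiint\big(u^\nu\varphi_t+(u^\nu)^2\varphi_x+u^\nu v^\nu\varphi_y-\pa_yu^\nu\varphi_y\big)\\
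-\frac{\sqrt\nu}{\ell_\nu}\iint u^\nu\varphi|_{y=0}+\iint u^\nu\varphi|_{t=0}=O(\sqrt\nu).
\end{multline}
The boundary term is absent if $\sigma=0$.

To treat general test functions, fix $\vartheta\in C_c^\infty(1,2)$ with integral one. Put $\vartheta_R(y)=R^{-1}\vartheta(y/R)$ and $\bar\varphi=\int_0^\infty\varphi\,dy$. Then $\varphi-\bar\varphi\vartheta_R$ has zero mean in $y$.

\emph{Compactness.} Let $\varphi\in C_c^\infty(\T\times(0,\infty))$ be independent of time. By the computation leading to \eqref{scaled}, $t\mapsto\iint u^\nu(\varphi-\bar\varphi\vartheta_R)$ is, up to a uniform error $O(\sqrt\nu)$, bounded in $H^1(0,T_*)$. On the other hand,
$$
\limsup_{\nu\to0}\ \sup_t\Big|\iint(u^\nu-U)\bar\varphi\vartheta_R\Big|\leq CR^{-1/2}.
$$
By the Arzel\`a-Ascoli theorem, a subsequence of $u^\nu$ converges to some $u$ weakly in $L^2_{\rm loc}$, uniformly in time.

Next, $\int_0^yu^\nu$ is locally uniformly Lipschitz in $x$, and its second $y$-derivative is bounded in $L^2$. By interpolation, a translation by $s$ in $x$ or in $y$ changes $u^\nu$ by $O(|s|^{1/2})$ in $L^2_{\rm loc}([0,T_*]\times\overline\Pi)$. Mollifying in space, we conclude that $u^\nu\to u$ strongly in this space.

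We may also assume that $v^\nu$, $\pa_yu^\nu$ and $u^\nu|_{y=0}$ converge weakly. Then $u$ satisfies conditions 1 and 2 of Definition \ref{def}. By \eqref{scaled}, it satisfies \eqref{weak} with $u_0=U$ for all test functions with $\bar\varphi=0$.

\emph{Identification of the pressure.} It remains to show that the left-hand side of \eqref{weak}, evaluated at $\varphi_R=\bar\varphi\vartheta_R$, tends to $0$ as $R\to\infty$. Write $u=U-w$. Since $\pa_yv=-\pa_xu$,
$$
\iiint Uv\,\pa_y\varphi_R=-\iiint u\,\pa_x(U\varphi_R).
$$
The terms which contain neither $w$ nor $\omega$ therefore cancel. Indeed
$$
U^2\pa_x\varphi_R-U\pa_x(U\varphi_R)+UU'\varphi_R=0,
$$
and the integral of $U\pa_t\varphi_R$ cancels the initial term. Using $|v|\leq C(1+y)$, the other terms are bounded by
$$
\frac CR\int_0^{T_*}\!\!\int_\T\int_R^{2R}\big(|w|+w^2+|\omega|\big)\leq CR^{-1/2}.
$$
Hence $u$ is a solution of \eqref{prandtl} on $[0,T_*]$ with datum $U$. This contradicts Theorem \ref{mainP}, and Theorem \ref{mainNS} is proved. \qed

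\begin{thebibliography}{99}
\bibitem{aronson} D. G. Aronson. Non-negative solutions of linear parabolic equations. \emph{Ann. Scuola Norm. Sup. Pisa} 22 (1968).
\bibitem{cb} C. S. Campolina and J. Bec. Boundary-layer detachment and infinite-Reynolds limit of two-dimensional wall-bounded flows. arXiv:2611.15239.
\bibitem{cgim} C. Collot, T.-E. Ghoul, S. Ibrahim and N. Masmoudi. On singularity formation for the two-dimensional unsteady Prandtl system around the axis. \emph{J. Eur. Math. Soc.} 24 (2022).
\bibitem{cgm} C. Collot, T.-E. Ghoul and N. Masmoudi. Singularities and unsteady separation for the inviscid two-dimensional Prandtl system. \emph{Arch. Ration. Mech. Anal.} 240 (2021).
\bibitem{dm} A.-L. Dalibard and N. Masmoudi. Separation for the stationary Prandtl equation. \emph{Publ. Math. IH\'ES} 130 (2019).
\bibitem{dpl} R. J. DiPerna and P.-L. Lions. Ordinary differential equations, transport theory and Sobolev spaces. \emph{Invent. Math.} 98 (1989).
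\bibitem{dgim} K. G. Duong, T.-E. Ghoul, S. Iyer and Y. Maekawa. Boundary-layer separation beyond the square-root law. arXiv:2610.01689.
\bibitem{E} W. E. Boundary layer theory and the zero-viscosity limit of the Navier-Stokes equation. \emph{Acta Math. Sin.} 16 (2000).
\bibitem{ee} W. E and B. Engquist. Blowup of solutions of the unsteady Prandtl's equation. \emph{Comm. Pure Appl. Math.} 50 (1997).
\bibitem{gvd} D. G\'erard-Varet and E. Dormy. On the ill-posedness of the Prandtl equation. \emph{J. Amer. Math. Soc.} 23 (2010).
\bibitem{grenier} E. Grenier. On the nonlinear instability of Euler and Prandtl equations. \emph{Comm. Pure Appl. Math.} 53 (2000).
\bibitem{gn} E. Grenier and T. T. Nguyen. $L^\infty$ instability of Prandtl layers. \emph{Ann. PDE} 5 (2019).
\bibitem{kato} T. Kato. Remarks on zero viscosity limit for nonstationary Navier-Stokes flows with boundary. In \emph{Seminar on Nonlinear Partial Differential Equations}, Springer, 1984.
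\bibitem{kv} I. Kukavica and V. Vicol. On the local existence of analytic solutions to the Prandtl boundary layer equations. \emph{Commun. Math. Sci.} 11 (2013).
\bibitem{kvw} I. Kukavica, V. Vicol and F. Wang. The van Dommelen and Shen singularity in the Prandtl equations. \emph{Adv. Math.} 307 (2017).
\bibitem{mr} N. Masmoudi and F. Rousset. Uniform regularity for the Navier-Stokes equation with Navier boundary condition. \emph{Arch. Ration. Mech. Anal.} 203 (2012).
\bibitem{mckean} H. P. McKean. Speed of approach to equilibrium for Kac's caricature of a Maxwellian gas. \emph{Arch. Ration. Mech. Anal.} 21 (1966).
\bibitem{nickel} K. Nickel. Einige Eigenschaften von L\"osungen der Prandtlschen Grenzschicht-Differentialgleichungen. \emph{Arch. Ration. Mech. Anal.} 2 (1958).
\bibitem{os} O. A. Oleinik and V. N. Samokhin. \emph{Mathematical Models in Boundary Layer Theory}. Chapman \& Hall/CRC, 1999.
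\bibitem{paddick} M. Paddick. Stability and instability of Navier boundary layers. \emph{Differential Integral Equations} 27 (2014).
\bibitem{prandtl} L. Prandtl. \"Uber Fl\"ussigkeitsbewegung bei sehr kleiner Reibung. \emph{Verh. III. Internat. Math.-Kongr.}, Heidelberg, 1904.
\bibitem{qr} L. Quarisa and J. L. Rodrigo. Instability of boundary layers with the Navier boundary condition. arXiv:2110.11297.
\bibitem{qr2} L. Quarisa and J. L. Rodrigo. Full instability of boundary layers with the Navier boundary condition. arXiv:2310.14999.
\bibitem{sc} M. Sammartino and R. E. Caflisch. Zero viscosity limit for analytic solutions of the Navier-Stokes equation on a half-space, I and II. \emph{Comm. Math. Phys.} 192 (1998).
\bibitem{st} W. R. Sears and D. P. Telionis. Boundary-layer separation in unsteady flow. \emph{SIAM J. Appl. Math.} 28 (1975).
\bibitem{swz} W. Shen, Y. Wang and Z. Zhang. Boundary layer separation and local behavior for the steady Prandtl equation. \emph{Adv. Math.} 389 (2021).
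\bibitem{vds} L. L. van Dommelen and S. F. Shen. The spontaneous generation of the singularity in a separating laminar boundary layer. \emph{J. Comput. Phys.} 38 (1980).
\bibitem{wwx} X.-P. Wang, Y.-G. Wang and Z. Xin. Boundary layers in incompressible Navier-Stokes equations with Navier boundary conditions for the vanishing viscosity limit. \emph{Commun. Math. Sci.} 8 (2010).
\bibitem{wz} Y.-G. Wang and S.-Y. Zhu. Back flow of the two-dimensional unsteady Prandtl boundary layer under an adverse pressure gradient. \emph{SIAM J. Math. Anal.} 52 (2020).
\end{thebibliography}

\end{document}
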